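\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\begin{document}

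\title[Infinitely many continua without symmetry]{Infinitely many solution continua for elliptic problems without symmetry and with generic weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35J61; Secondary: 35B32, 35B27, 47H11}
\keywords{solution continua; concave-convex nonlinearity; perturbation from symmetry; supercritical exponent}

\begin{abstract}
We consider the Dirichlet problem for
\[
-\De u=a(x)|u|^{p-2}u+g_\la(x,u,\nabla u),\qquad 2<p<\infty,
\]
on an arbitrary bounded $C^2$-domain, the model case being the concave-convex problem of Ambrosetti, Brezis and Cerami. We find a residual set of positive continuous weights $a$ such that, for \emph{every} term $g$ of lower order, there are infinitely many disjoint continua of sign-changing solutions over each bounded parameter interval. The term $g$ need not be odd, variational or small, and $p$ may be supercritical. For each subcritical $p$ we also obtain the conclusion of the Bahri--Lions conjecture, for all forcing terms at once, after an arbitrarily small uniform change of the constant weight. If the domain is diffeomorphic to a ball or an annulus and the weight of the concave term is generic, then infinitely many continua of solutions with nested nodal domains bifurcate from $(\la,u)=(0,0)$.
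\end{abstract}

\maketitle

\section{Introduction}

The Dirichlet problem
\begin{equation}\label{ABC}
\left\{
\begin{aligned}
-\De u&=\la|u|^{q-2}u+|u|^{p-2}u&&\text{in }\Om,\\
u&=0&&\text{on }\pa\Om,
\end{aligned}
\right.
\end{equation}
on a bounded domain $\Om\subset\R^N$ with $1<q<2<p$ goes back to Ambrosetti, Brezis and Cerami \cite{ABC}. If $p<2^*=\frac{2N}{(N-2)^+}$, it has an unbounded sequence of solutions for each $\la\in\R$, and for $\la>0$ also a sequence of solutions tending to zero; see \cite{ABC,BW,Wa}. All of these are minimax points of an even functional. Bartsch and Mandel \cite{BM} showed that for radial problems on an annulus one needs neither oddness, nor a functional, nor an upper bound for $p$. They obtained infinitely many continua, labelled by the number of nodal annuli, which start at $(0,0)$, reach larger and larger values of $\la$, and then extend to $\la=-\infty$. In \cite[Remark~2.2]{BM} they pose the problem of finding such continua on general domains.

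Without radial symmetry, already the existence of infinitely many solutions is a long-standing question when the nonlinearity is not odd. Its classical test case is
\begin{equation}\label{forced}
-\De u=a(x)|u|^{p-2}u+h\quad\text{in }\Om,\qquad u=0\quad\text{on }\pa\Om,
\end{equation}
with $a\equiv1$. After work of Struwe \cite{St}, Bahri and Berestycki \cite{BB} and Rabinowitz \cite{Ra}, Bahri and Lions \cite{BL} and Tanaka \cite{Ta} found infinitely many solutions for $p<\frac{2N-2}{(N-2)^+}$. The Bahri--Lions conjecture asserts the same for all $p<2^*$. In that range Bahri \cite{Ba} proved it for generic $h$, and Molle and Passaseo \cite{MP} treat special domains. If $h$ is replaced by a term growing like $|u|^{r-1}$, the method of \cite{BL,Ta} requires $r<p-\frac N2(p-2)$. A recent preprint of Li and Li \cite{LL}, which we do not use, announces infinitely many solutions for subcritical $C^1$-nonlinearities $f(x,u)$ that are $o(u)$ at zero and satisfy the Ambrosetti--Rabinowitz condition; it does not cover \eqref{forced}. All these works are variational and subcritical.

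In this paper we allow any bounded $C^2$-domain, any $p>2$ and any perturbation of lower order, which may depend on $\nabla u$. In return we assume that the continuous weight $a$ is generic in the sense of Baire. The generic set does not depend on the perturbation. We obtain infinitely many disjoint continua over every bounded interval of parameters, and hence bifurcation from infinity at every $\la$. For $p<2^*$ the same weights give infinitely many solutions of \eqref{forced} for all $h\in H^{-1}(\Om)$. For $p>2^*$ some weights have to be excluded, because of Pohozaev's identity. We also prove a generic result on bifurcation from $(0,0)$.

Three obstacles have to be dealt with. First, there is no nodal invariant that separates solutions, and for $a\equiv1$, $p\neq2^*$ there is no entire solution of finite energy from which solutions could be glued. We show that rapidly decaying entire solutions do exist for suitable weights arbitrarily close to $1$. Second, their linearization is not explicitly known. We remove its kernel by a further change of the weight. Third, a large perturbation leaves no known solution to which the entire solutions could be attached. We therefore fill all of $\Om$ with small copies of one entire solution, grouped so that they act on the linearized equation like Dirichlet obstacles. This yields an a priori estimate which does not depend on the number of copies, and all lower order terms become negligible.

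Some of these ideas have well-known antecedents. Entire solutions with many peaks along a circle were constructed for $p=2^*$ in \cite{DMPP}. Generic nondegeneracy is a classical theme, see \cite{ST}. That many small obstacles or scatterers act like a potential is known from \cite{RT,CM,FHT}. We prove the versions that we need.

The paper is organized as follows. Section~\ref{sec:results} contains the hypotheses and the main theorems. In Section~\ref{sec:transform} we rescale the problem, define approximate solutions and state the rescaled result, Theorem~\ref{Thm 4}. The linear a priori estimate is derived in Section~\ref{sec:apriori}. In Section~\ref{sec:proof} we combine it with degree theory and Baire's theorem. Section~\ref{sec:small} deals with bifurcation from $(0,0)$. The entire solution is constructed in Appendix~A and made nondegenerate in Appendix~B.

\section{Statement of results}\label{sec:results}

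Throughout, $\Om\subset\R^N$ is a bounded domain of class $C^2$, $N\ge2$, and $1<q<2<p<\infty$. We write $[z]^s=|z|^{s-1}z$ and $\jb x=(1+|x|^2)^{1/2}$. The set $\cP$ of positive functions in $C(\ov\Om)$ carries the maximum norm. A subset of $\cP$ is residual if it contains a countable intersection of open dense sets; it is then dense. We consider
\begin{equation}\label{eq}
\left\{
\begin{aligned}
-\De u&=f_\la(x,u,\nabla u)&&\text{in }\Om,\\
u&=0&&\text{on }\pa\Om,
\end{aligned}
\right.
\end{equation}
under the following hypotheses, in which $a,c\in\cP$.
\begin{itemize}
\item[(A1)] $(\la,x,z,\xi)\mapsto f_\la(x,z,\xi)$ is continuous on $\R\times\ov\Om\times\R\times\R^N$.
\item[(A2)] For each $\La>0$ there are $M>0$ and $\theta\in[0,1)$ such that
\[
\big|f_\la(x,z,\xi)-a(x)[z]^{p-1}\big|\le M\big(1+|z|+|\xi|^{2/p}\big)^{\theta(p-1)}\quad\text{for }|\la|\le\La .
\]
\item[(A3)] As $(\la,z,\xi)\to(0^+,0,0)$ we have, uniformly in $x$,
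\[
f_\la(x,z,\xi)=\la c(x)[z]^{q-1}+o\big(\la|z|^{q-1}+|z|+|\xi|\big).
\]
\end{itemize}
All three hold for
\[
f_\la(x,z,\xi)=\la c(x)|z|^{q-2}z+g(x,z,\xi)+a(x)|z|^{p-2}z
\]
if $g$ is continuous and $|g|\le C(|z|^{r}+|\xi|^{s})$ with $1<r<p-1$ and $1<s<2-\frac2p$. Conditions (A1), (A2) also admit arbitrary continuous forcing, potential and drift terms.

Solutions of \eqref{eq} are weak solutions in $X=\{u\in C^1(\ov\Om):u|_{\pa\Om}=0\}$. They belong to $W^{2,r}(\Om)$ for all $r<\infty$. Let
\[
\cS_\La=\{(\la,u)\in[-\La,\La]\times X:(\la,u)\text{ solves }\eqref{eq}\},
\]
and let $\pr$ denote the projection onto the parameter. A connected component $\cC$ of $\cS_\La$ is called \emph{spanning} if it is compact and $\pr(\cC)=[-\La,\La]$.

\begin{thm}\label{Thm 1}
There is a residual set $\cA\subset\cP$, depending only on $\Om$ and $p$, such that the following holds for all $a\in\cA$, all $f$ satisfying (A1), (A2), and all $\La>0$.
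\begin{itemize}
\item[(i)] $\cS_\La$ has infinitely many spanning components $\cC_j$, $j\in\N$.
\item[(ii)] They can be chosen so that $\max u\ge j$ and $\min u\le-j$ for all $(\la,u)\in\cC_j$. In particular, for every $\la\in\R$ problem \eqref{eq} has an unbounded sequence of sign-changing solutions.
\item[(iii)] If $\sigma<\frac N2(p-2)$, there are arbitrarily large $A$ such that at least $\exp(A^\sigma)$ spanning components lie in $\{\|u\|_\infty\le A\}$.
\end{itemize}
\end{thm}

\begin{thm}\label{Thm 2}
If $p<2^*$, then $\cA$ can be chosen so that for all $a\in\cA$ and all $h\in H^{-1}(\Om)$ problem \eqref{forced} has solutions $u_j\in H^1_0(\Om)$ with $\|u_j\|_{L^2}\to\infty$.
\end{thm}

\begin{thm}\label{Thm 3}
Let $\ov\Om$ be $C^\infty$-diffeomorphic to a closed ball or to a closed annulus. For each $c$ in a residual subset of $\cP$ there is an infinite set $J\subset\N$ with the following property. If $f$ satisfies (A1), (A3), then \eqref{eq} has compact connected sets of solutions $\cD_j^\pm\subset\R\times X$, $j\in J$, such that:
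\begin{itemize}
\item[(i)] $\pr(\cD_j^\pm)=[0,\La_j]$ with $\La_j>0$, and $\cD_j^\pm\cap(\{0\}\times X)=\{(0,0)\}$.
\item[(ii)] If $(\la,u)\in\cD_j^\pm$ and $\la>0$, then the zero set of $u$ in $\Om$ consists of $j$ nested hypersurfaces diffeomorphic to spheres. There are exactly $j+1$ nodal domains, and $\pm u>0$ on the innermost one.
\end{itemize}
In particular, any two of these continua meet only in $(0,0)$.
\end{thm}

\begin{bem}
\begin{itemize}
\item[a)] Since $\cA$ is dense, for each $\eta>0$ there is a single weight with $|a-1|<\eta$ which works for all perturbations. In \cite{Ba}, by contrast, it is the perturbation that has to be generic.
\item[b)] Theorem~\ref{Thm 1} becomes false if one asks for all weights, or for a dense set of weights in $C^1(\ov\Om)$. Indeed, let $\Om$ be star-shaped with respect to $0$ and $p>2^*$. By Pohozaev's identity \cite{Po}, problem \eqref{forced} with $h=0$ has only the trivial solution in $X$ whenever $x\cdot\nabla a<(\frac{N-2}2p-N)a$ on $\ov\Om$. This holds on a $C^1$-neighbourhood of $a\equiv1$.
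\item[c)] We do not settle the Bahri--Lions conjecture for $a\equiv1$. Nor do we recover the whole picture of \cite{BM}: we have no lower bound for $\La_j$ in Theorem~\ref{Thm 3}, and we do not know whether the continua $\cD_j^\pm$ are connected to those of Theorem~\ref{Thm 1}.
\end{itemize}
\end{bem}

\section{Transforming the problem}\label{sec:transform}

For $0<\ell\le1$ we set $G=\ell^{-1}\Om$, $E=\ell^{-2/(p-2)}$ and $u(x)=Ev(x/\ell)$. Then \eqref{eq} becomes
\begin{equation}\label{eq G}
-\De v=\tilde a(x)[v]^{p-1}+\tilde g_\la(x,v,\nabla v)\quad\text{in }G,\qquad v=0\quad\text{on }\pa G,
\end{equation}
where $\tilde a(x)=a(\ell x)$ and $\tilde g_\la(x,z,\xi)=E^{1-p}f_\la(\ell x,Ez,E^{p/2}\xi)-\tilde a(x)[z]^{p-1}$. By (A2),
\begin{equation}\label{g small}
|\tilde g_\la(x,z,\xi)|\le ME^{-(1-\theta)(p-1)}\big(1+|z|+|\xi|^{2/p}\big)^{p-1}\quad\text{for }|\la|\le\La .
\end{equation}
We therefore look for solutions of \eqref{eq G} that survive perturbations of a size independent of $\ell$. Let $X_G$ be defined like $X$, and fix
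\[
\kappa=2N+4,\qquad\beta=\min\{1,p-2\},\qquad m=(\kappa+1)(1+1/\beta).
\]
Given $\eta\in(0,1)$, our building block is a pair $(b,W)$ with the following properties.
\begin{itemize}
\item[(B1)] $b\in C(\R^N)$, $b-1$ has compact support, and $\|b-1\|_\infty<\eta$.
\item[(B2)] $W\in C^1(\R^N)$ solves $-\De W=b[W]^{p-1}$, and $|W|+|\nabla W|\le C\jb x^{-m}$.
\item[(B3)] For some $n\ge2$, $W$ has everywhere the same sign as $\operatorname{Im}(x_1+ix_2)^n$.
\end{itemize}
Since $m(p-2)\ge N+3$, the potential $V=(p-1)b|W|^{p-2}$ satisfies
\begin{equation}\label{V decay}
0\le V\le C_V\jb x^{-N-3}.
\end{equation}
We also need a nondegeneracy condition.
\begin{itemize}
\item[(B4)] If $N=2$, the equation $-\De\phi=V\phi$ has no bounded solution $\phi\not\equiv0$ on $\R^N$. If $N\ge3$, no such solution tends to $0$ at infinity, and none satisfies $\int V\phi=0$.
\end{itemize}
The next two propositions are proved in the appendices.

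\begin{prop}\label{Prop A}
For each $\eta\in(0,1)$ there is a pair satisfying (B1)--(B3).
\end{prop}

\begin{prop}\label{Prop B}
For each $\eta\in(0,1)$ there is a pair satisfying (B1)--(B4).
\end{prop}

Fix a pair as in Proposition~\ref{Prop B}, and let $\Ga$ be the fundamental solution of $-\De$. If $N\ge3$, the operator $\Ga V:\phi\mapsto\Ga*(V\phi)$ is compact on $L^\infty(\R^N)$ and its values tend to $0$ at infinity. By (B4), $I-\Ga V$ is invertible, and we have
\[
\Phi:=(I-\Ga V)^{-1}1,\qquad Q:=\int_{\R^N}V\Phi\neq0 .
\]
If $Q<0$, a copy of $V$ acts from a distance like an obstacle. We do not know the sign of $Q$. The next lemma will allow us to form clusters of copies that act like obstacles in either case.

\begin{lem}\label{Lem well}
Let $N\ge3$. There is $\tau$ with $\tau Q>0$ such that the bounded solutions of $-\De\psi=\tau1_{B_1}\psi$ on $\R^N$ are the multiples of one function $\Psi$, and $\Psi=1-\gamma|x|^{2-N}$ for $|x|\ge1$, with $\gamma>0$.
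\end{lem}

\begin{proof}
By Liouville's theorem the bounded solutions are those of $\psi=\alpha+\tau\Ga*(1_{B_1}\psi)$, $\alpha\in\R$. The operator $K$ on $L^2(B_1)$ with kernel $\Ga(x-y)$ is compact, self-adjoint and positive, and its largest eigenvalue $1/\tau_1$ has a positive eigenfunction. If $1/\tau$ is not an eigenvalue, there is a unique solution $\Psi$ with $\alpha=1$. It is radial, so outside $B_1$
\[
\Psi=1+\tau\big((I-\tau K)^{-1}1,1\big)_{L^2(B_1)}\,\Ga .
\]
The coefficient of $\Ga$ is negative for $\tau<0$, and it tends to $-\infty$ as $\tau\downarrow\tau_1$. Hence both signs of $\tau$ are available.
\end{proof}

Let $D$ be a large parameter. Choose a smooth function $0\le\chi_0\le1$ supported in $B_{1/3}$ and equal to $1$ on $B_{1/4}$, and set
\[
W_D=\chi_0(\cdot/D)W,\qquad V_D=(p-1)b|W_D|^{p-2}.
\]
The radius $\rho$ of a cluster and the distance $T$ between clusters are
\[
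\rho=1\quad\text{if }N=2,\qquad\rho=(\tau D^N/Q)^{1/2}\quad\text{if }N\ge3,\qquad T=D\rho .
\]
One cluster, the set of centres of all clusters, and the set of all sites are given by
\[
Z_0=D\Z^N\cap B_\rho,\qquad Y=\{y\in T\Z^N:B_{T/2}(y)\subset G\},\qquad Z=Y+Z_0 .
\]
For large $D$ the balls $B_{D/3}(\zeta)$, $\zeta\in Z$, are disjoint, those with $\zeta\in y+Z_0$ lie in $B_{T/2}(y)$, and $b=1$ outside $B_{D/4}$.

There is $r_\Om>0$ such that $\Om$ is a union of balls of radius $r_\Om$. From now on we assume $\ell\le r_\Om/(NT)$. Then $G$ is a union of balls of radius $NT$, each of which contains a point of $Y$. Consequently
\begin{equation}\label{dense}
\operatorname{dist}(x,Y)\le2NT\quad\text{for }x\in G,\qquad\#Z\ge c_D\ell^{-N},
\end{equation}
with $c_D>0$ independent of $\ell$. For $a_0\in\cP$ and $s\in\{-1,1\}^Z$ we define
\begin{gather*}
b_Z=1+\sum_{\zeta\in Z}(b-1)(\cdot-\zeta),\qquad
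w_s=\sum_{\zeta\in Z}s_\zeta\,a_0(\ell\zeta)^{-\frac1{p-2}}W_D(\cdot-\zeta),\\
P=\sum_{\zeta\in Z}V_D(\cdot-\zeta),\qquad L=-\De-P .
\end{gather*}
Finally let $\delta=D^{-(\kappa+1)/\beta}$ and $\eps=D^{-m}$, and let $\cO_s\subset X_G$ be the open $C^1$-ball of radius $\delta$ around $w_s$.

\begin{thm}\label{Thm 4}
Let $a_0\in\cP$, let (B1)--(B4) hold, and let $D$ be sufficiently large. Then there are $\ell_0,\eps'>0$ such that the following holds for all $\ell\le\ell_0$, all $s\in\{-1,1\}^Z$ and all $\tilde a\in C(\ov G)$ with $\|\tilde a-a_0(\ell\,\cdot)b_Z\|_\infty\le\eps$.
\begin{itemize}
\item[(i)] Let $\tilde g$ be continuous with $\|\tilde g_\la(\cdot,v,\nabla v)\|_\infty\le\eps$ for $|\la|\le\La$ and $v\in\ov{\cO_s}$. Then the set of solutions of \eqref{eq G} with $|\la|\le\La$ has a spanning component contained in $[-\La,\La]\times\cO_s$.
\item[(ii)] Let $p<2^*$ and $\|\tilde h\|_{H^{-1}(G)}\le\eps'$. Then $-\De v=\tilde a[v]^{p-1}+\tilde h$ has a solution $v=v_0+\phi\in H^1_0(G)$ with $v_0\in\cO_s$ and $\|\phi\|_{H^1}\le1$.
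\end{itemize}
\end{thm}

Here $\|\phi\|_{H^1}^2=\int_G(|\nabla\phi|^2+\phi^2)$, and $H^{-1}(G)$ carries the dual norm.

\section{A priori estimates}\label{sec:apriori}

We begin with a single cluster, whose potential is $P_0=\sum_{\zeta\in Z_0}V_D(\cdot-\zeta)$.

\begin{lem}\label{Lem local}
Let $D=D_k\to\infty$. Let $\phi_k$ solve $-\De\phi_k=P_0\phi_k+h_k$ in $B_{T/2}$, where $|\phi_k|\le1$ and $\rho^2\|h_k\|_\infty\to0$.
\begin{itemize}
\item[(i)] If $N=2$, then $\phi_k\to0$ locally uniformly in $\R^2$.
\item[(ii)] If $N\ge3$, then along a subsequence $\phi_k(\rho\,\cdot)\to\alpha\Psi$ locally uniformly in $\{|x|>1\}$, for some $\alpha\in\R$. If $\alpha=0$, the convergence is locally uniform in $\R^N$.
\end{itemize}
\end{lem}

\begin{proof}
If $N=2$, then $P_0=V_D$. Every subsequence of $(\phi_k)$ has a further subsequence converging in $C^1_{loc}$ to a bounded solution of $-\De\phi=V\phi$, and (i) follows from (B4).

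Let $N\ge3$. We omit the index $k$. All terms $o(1)$ below are uniform in $x$ and $\zeta$. The intermediate length $r=D^{5/4}$ satisfies
\[
D/r\to0,\qquad r/\rho\to0,\qquad r^2D^{-N}\to0 .
\]
Let $\mu_r=r^{-N}\mu(\cdot/r)\ge0$ be a radial mollifier supported in $B_r$, and set $\psi=\mu_r*\phi$ and $\Ga_r=\Ga-\Ga*\mu_r$. Then $|\psi|\le1$ and $|\nabla\psi|\le C/r$. The kernel $\Ga_r\ge0$ vanishes outside $B_r$, it satisfies $0\le\Ga-\Ga_r\le Cr^{2-N}$, and
\begin{equation}\label{repr}
\phi-\psi=\Ga_r*(P_0\phi+h)\quad\text{in }B_{T/3}.
\end{equation}

{\it Step 1: The function $\phi$ near a site.}\; Let $\zeta\in D\Z^N$, let $I_\zeta=\zeta+[-\frac D2,\frac D2]^N$ and let $x\in I_\zeta\cap B_{T/3}$. For every other lattice point $\zeta'$ we have $|x-\zeta'|\ge\frac12|\zeta-\zeta'|$, so the distance from $x$ to $B_{D/3}(\zeta')$ is at least $\frac16|\zeta-\zeta'|$. Hence the contribution of $h$ and of all sites $\zeta'\ne\zeta$ to \eqref{repr} at $x$ is bounded by
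\[
Cr^2\|h\|_\infty+C\|V\|_{L^1}\sum_{0<|\zeta'-\zeta|\le6r}|\zeta-\zeta'|^{2-N}\le Cr^2\big(\|h\|_\infty+D^{-N}\big)=o(1).
\]
This shows
\begin{equation}\label{empty}
\phi=\psi+o(1)\quad\text{on }I_\zeta\cap B_{T/3}\quad\text{if }\zeta\notin Z_0 .
\end{equation}
If $\zeta\in Z_0$, we also use $\Ga-\Ga_r=o(1)$ and $\psi=\psi(\zeta)+o(1)$ on $I_\zeta$. We obtain $\phi(\zeta+\cdot)=\hat\phi+o(1)$ on $I_0$, where
\[
\hat\phi:=\psi(\zeta)+\Ga*\big(V_D\,\phi(\zeta+\cdot)\big)
\]
is uniformly bounded on $\R^N$. Since $V_D$ is supported in $I_0$ and $\|\Ga*(V-V_D)\|_\infty\to0$, it follows that $(I-\Ga V)\hat\phi=\psi(\zeta)+o(1)$ in $L^\infty(\R^N)$. Thus $\hat\phi=\psi(\zeta)\Phi+o(1)$. For $\zeta\in Z_0$ we conclude
\begin{equation}\label{occupied}
\phi=\psi(\zeta)\Phi(\cdot-\zeta)+o(1)\ \text{ on }I_\zeta,\qquad
\int V_D(\cdot-\zeta)\phi=Q\psi(\zeta)+o(1).
\end{equation}

{\it Step 2: The limit equation.}\; We have $-\De\psi=\mu_r*(P_0\phi+h)$, and a ball of radius $2r$ contains at most $C(r/D)^N$ sites. Hence $|\De\psi|\le CD^{-N}+\|h\|_\infty\le C\rho^{-2}$. A subsequence of $\psi(\rho\,\cdot)$ therefore converges in $C^1_{loc}(\R^N)$ to a bounded function $\psi_\infty$.

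Let $\chi\in C_c^\infty(\R^N)$. On $B_{D/3}(\zeta)$ we have $\mu_r*\chi(\cdot/\rho)=\chi(\zeta/\rho)+o(1)$. Moreover $\rho^{2-N}Q=\tau(D/\rho)^N$, and $\rho^{2-N}\#Z_0$ is bounded. So \eqref{occupied} yields
\begin{align*}
-\int\psi(\rho x)\De\chi(x)\,dx
&=\rho^{2-N}\int(P_0\phi+h)\,\big(\mu_r*\chi(\cdot/\rho)\big)\\
&=\tau\Big(\frac D\rho\Big)^N\sum_{\zeta\in Z_0}\psi(\zeta)\chi(\zeta/\rho)+o(1)\ \to\ \tau\int_{B_1}\psi_\infty\chi .
\end{align*}
By Lemma~\ref{Lem well}, $\psi_\infty=\alpha\Psi$. Both claims in (ii) now follow from \eqref{empty} and \eqref{occupied}.
\end{proof}

The maximum principle turns this local information into an estimate that does not depend on the number of clusters.

\begin{lem}\label{Lem global}
There is $D_0$ such that for all $D\ge D_0$, all $\ell\le r_\Om/(NT)$ and all $\phi\in X_G$ with $\De\phi\in L^\infty(G)$ we have
\[
\|\phi\|_\infty\le D^\kappa\|L\phi\|_\infty .
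\]
\end{lem}

\begin{proof}
Otherwise there are $D=D_k\to\infty$, $\ell_k$ and $\phi_k$ with $\|\phi_k\|_\infty=1$ and $\|L\phi_k\|_\infty<D^{-\kappa}$. Since $\rho^2\le CD^N$,
\begin{equation}\label{rhs}
\rho^2\|L\phi_k\|_\infty\le CD^{-N-4}.
\end{equation}
We fix constants $R\ge2$ and $\vartheta,C_1\ge0$ with
\begin{equation}\label{choice R}
\vartheta+2C_1R^{-N-1}<1
\end{equation}
as follows. If $N=2$, take $\vartheta=0$, $C_1=C_V$ and $R$ large. If $N\ge3$, take $C_1=0$ and $R$ so large that $\vartheta:=1-\gamma R^{2-N}>0$. Set
\[
\tilde\phi_k=\phi_k(\rho\,\cdot),\qquad\tilde Y=\rho^{-1}Y\subset D\Z^N,\qquad
O=\rho^{-1}G\setminus\bigcup_{y\in\tilde Y}\ov{B_R(y)} .
\]
We may assume that $S_k:=\sup_O|\tilde\phi_k|$ converges to some $S$.

{\it Step 1: Estimate on $\pa O$.}\; We claim that $\limsup_k\max_{\pa O}|\tilde\phi_k|\le\vartheta S$. As $\phi_k=0$ on $\pa G$, only the spheres $\pa B_R(y)$ matter. By \eqref{rhs}, Lemma~\ref{Lem local} applies to $\phi_k(\rho y_k+\cdot)$ for any choice of $y_k\in\tilde Y$ and along any subsequence. For $N=2$ this proves the claim. For $N\ge3$ every limit $\alpha\Psi$ satisfies $|\alpha\Psi(x)|\le S$ for all $|x|>R$. Letting $|x|\to\infty$ gives $|\alpha|\le S$, and so $|\alpha\Psi|\le\vartheta S$ on $\pa B_R$.

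{\it Step 2: Estimate in $O$.}\; For large $k$ the function $F(x)=\sum_{y\in\tilde Y}|x-y|^{-N-1}$ satisfies
\[
0\le F\le R^{-N-1}+CD^{-N-1}\le2R^{-N-1}\quad\text{on }\ov O .
\]
By \eqref{dense},
\[
\De F=3(N+1)\sum_{y\in\tilde Y}|x-y|^{-N-3}\ge(2ND)^{-N-3}\quad\text{in }O .
\]
In $O$ we also have $\rho^2P(\rho\,\cdot)\le C_1\De F$. For $N=2$ this follows from \eqref{V decay}, and for $N\ge3$ the left hand side vanishes because $\rho+D/3<2\rho$. Together with \eqref{rhs} we get $|\De\tilde\phi_k|\le t_k\De F$ in $O$, with constants $t_k\to C_1S$. Thus $\pm\tilde\phi_k+t_kF$ is subharmonic in $O$. Step~1 gives
\[
S\le\vartheta S+2C_1R^{-N-1}S,
\]
and $S=0$ by \eqref{choice R}.

{\it Step 3: Conclusion.}\; Since $S=0$, for $N\ge3$ all limits in Step~1 have $\alpha=0$. Hence in every dimension Lemma~\ref{Lem local} shows that $\tilde\phi_k\to0$ uniformly on $\bigcup_{y\in\tilde Y}\ov{B_R(y)}$ as well. This contradicts $\|\phi_k\|_\infty=1$.
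\end{proof}

\section{Proof of Theorem \ref{Thm 1}, Theorem \ref{Thm 2} and Theorem \ref{Thm 4}}\label{sec:proof}

We use the Leray--Schauder continuation principle in the following form, see \cite{Ma}. Let $I$ be a compact interval, $\cO$ a bounded open subset of a Banach space, and $(\la,v)\mapsto K_\la(v)$ a compact map on $I\times\ov\cO$. Assume that no $K_\la$ has a fixed point on $\pa\cO$ and that $\deg(\mathrm{id}-K_\la,\cO,0)\ne0$ for some $\la$. Then the compact set $\{(\la,v):v=K_\la(v)\}$ has a connected component which projects onto $I$.

\begin{proof}[Proof of Theorem \ref{Thm 4}]
Constants $C$ may depend on $\Om,p,a_0,b,W$, but not on $D,\ell,s,\tilde a$. The choice of $m$ gives
\[
\eps=\delta^{1+\beta}=D^{-\kappa-1}\delta .
\]
Given $D\ge D_0$, choose $\ell_0\le\min\{1,r_\Om/(NT)\}$ such that $|a_0(x)-a_0(x')|\le\eps$ for $|x-x'|\le\ell_0D$. On $B_{D/3}(\zeta)$ we then have $|\tilde a-a_0(\ell\zeta)b(\cdot-\zeta)|\le C\eps$, and (B2) implies $|\De W_D+b[W_D]^{p-1}|\le CD^{-m}$. Outside these balls $w_s$ and $P$ vanish. Hence
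\begin{equation}\label{error}
\big|\De w_s+\tilde a[w_s]^{p-1}\big|+\big|(p-1)\tilde a|w_s|^{p-2}-P\big|\le C\eps\quad\text{in }G .
\end{equation}
By Lemma~\ref{Lem global}, the Fredholm alternative and $W^{2,r}$-theory, $L$ has a compact inverse $L^{-1}:L^\infty(G)\to X_G$. The boundaries $\pa G$ are of class $C^2$ uniformly in $\ell\le1$. Local estimates therefore give $\|\phi\|_{C^1}\le C(\|\phi\|_\infty+\|\De\phi\|_\infty)$ for $\phi\in X_G$. Since $|P|\le C$, we obtain
\begin{equation}\label{inverse}
\|L^{-1}h\|_{C^1}\le CD^\kappa\|h\|_\infty .
\end{equation}

{\it Proof of (i):}\; The function $v=w_s+\phi$ solves \eqref{eq G} if and only if $\phi=K_\la(\phi)$, where
\[
K_\la(\phi)=L^{-1}\Big(\De w_s+\tilde a[w_s+\phi]^{p-1}-P\phi+\tilde g_\la(\cdot,v,\nabla v)\Big).
\]
The function $z\mapsto|z|^{p-2}$ is $\beta$-H\"older continuous on bounded sets. For $\|\phi\|_{C^1}\le\delta$ we thus infer from \eqref{error} and \eqref{inverse} that
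\[
\|K_\la(\phi)\|_{C^1}\le CD^\kappa(\eps+\delta^{1+\beta})\le C\delta/D\le\delta/2
\]
if $D$ is large. So $K_\la$ has no fixed point on the boundary of the ball of radius $\delta$, and the degree equals $1$. The set of solutions in $[-\La,\La]\times\cO_s$ is therefore compact and has a component projecting onto $[-\La,\La]$. This set is open and closed in the set of all solutions with $|\la|\le\La$, so the component is a spanning component.

{\it Proof of (ii):}\; Part (i) with $\tilde g=0$ provides $v_0\in\cO_s$ with $-\De v_0=\tilde a[v_0]^{p-1}$. For large $D$ the potential $P_1=(p-1)\tilde a|v_0|^{p-2}$ satisfies
\[
\|P_1-P\|_\infty\le C(\eps+\delta^\beta)\le\tfrac12D^{-\kappa}.
\]
Applying Lemma~\ref{Lem global} to the Dirichlet eigenfunctions of $L_1=-\De-P_1$, we see that all eigenvalues have modulus at least $\frac12D^{-\kappa}$. As $|P_1|\le C$, the spectral theorem shows that $L_1^{-1}:H^{-1}(G)\to H^1_0(G)$ has norm at most $CD^\kappa$. We have to solve
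\[
\phi=L_1^{-1}\big(\mathcal R(\phi)+\tilde h\big),\qquad
\mathcal R(\phi)=\tilde a\big([v_0+\phi]^{p-1}-[v_0]^{p-1}\big)-P_1\phi .
\]
We have $\mathcal R(0)=0$ and, with $t=|\phi|+|\phi'|$,
\[
|\mathcal R(\phi)-\mathcal R(\phi')|\le C(t^\beta+t^{p-2})|\phi-\phi'| .
\]
The space $H^1(\R^N)$ embeds into $L^{2+\beta}(\R^N)$ and $L^p(\R^N)$. Hence $\mathcal R:H^1_0(G)\to H^{-1}(G)$ has Lipschitz constant at most $Cr^\beta$ on the ball of radius $r\le1$. The contraction principle applies once $r$ and then $\eps'$ are small, independently of $\ell$, $s$ and $\tilde a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm 1}]
For $n\in\N$ let $\cA_n$ be the set of all $a\in\cP$ for which there is $A\ge n$ with the following property. Whenever $\La\le n$ and $f$ satisfies (A1) and the inequality in (A2) with $M=n$, $\theta=1-\frac1n$, the set $\cS_\La$ has at least $\exp(A^{N(p-2)/2-1/n})$ spanning components on which
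\[
\max u\ge n,\qquad\min u\le-n,\qquad\|u\|_\infty\le A .
\]
Every $a\in\bigcap_n\cA_n$ has the properties (i)--(iii). So it suffices to show that the interior of $\cA_n$ is dense.

Let $a_0\in\cP$ and $\eta\in(0,1)$, and take $(b,W)$ from Proposition~\ref{Prop B}. Since $W$ changes sign, there are $c_0,C_0>0$ such that for large $D$ the sets $\cO_s$ are pairwise disjoint and
\begin{equation}\label{size}
\max_{\ov{B_{D/4}(\zeta)}}(\pm v)\ge c_0,\qquad\|v\|_{C^1}\le C_0\qquad\text{for all }v\in\ov{\cO_s},\ \zeta\in Z .
\end{equation}
Fix such a $D$ for which Theorem~\ref{Thm 4} holds. For $\ell\le\ell_0$ the weight $a_\ell=a_0\,b_Z(\cdot/\ell)\in\cP$ satisfies $\|a_\ell-a_0\|_\infty\le\eta\|a_0\|_\infty$.

Let $a\in\cP$ with $\|a-a_\ell\|_\infty<\eps$. If $\ell$ is small, then by \eqref{g small} and \eqref{size} the hypothesis of Theorem~\ref{Thm 4}~(i) holds for all such $a$ and all $f$ in the definition of $\cA_n$. Scaling back and using \eqref{dense}, we find at least $2^{c_D\ell^{-N}}$ spanning components of $\cS_\La$, on which $\max(\pm u)\ge c_0E$ and $\|u\|_\infty\le A:=C_0E$. Since $\ell^{-N}=E^{N(p-2)/2}$ and $E\to\infty$ as $\ell\to0$, the weight $a_\ell$ is an interior point of $\cA_n$ for small $\ell$.
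\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm 2}]
Let $\|h\|_*$ be the norm dual to $\|\nabla\cdot\|_{L^2(\Om)}$. Let $\cA_n'$ be the set of all $a\in\cP$ such that \eqref{forced} has a solution with $\|u\|_{L^2}\ge n$ whenever $\|h\|_*\le n$. Take $D$, $a_\ell$ and $a$ as in the previous proof. The rescaled forcing term $\tilde h=E^{1-p}h(\ell\,\cdot)$ satisfies
\[
\|\tilde h\|_{H^{-1}(G)}\le E^{1-p}\ell^{-N}\ell^{\frac{N-2}2}\|h\|_*=\ell^{\frac2{p-2}-\frac{N-2}2}\|h\|_* .
\]
The exponent is positive because $p<2^*$. For small $\ell$, Theorem~\ref{Thm 4}~(ii) therefore applies to all $h$ with $\|h\|_*\le n$. By \eqref{size} and \eqref{dense} we have $\|v_0\|_{L^2(G)}\ge c_1\ell^{-N/2}$ with $c_1>0$ independent of $\ell$. The corresponding solution of \eqref{forced} satisfies
\[
\|u\|_{L^2(\Om)}=E\ell^{N/2}\|v_0+\phi\|_{L^2(G)}\ge E(c_1-\ell^{N/2})\ge n
\]
for small $\ell$. Hence $\cA_n'$ has dense interior, and we take $\cA=\bigcap_n(\cA_n\cap\cA_n')$.
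\end{proof}

\section{Proof of Theorem \ref{Thm 3}}\label{sec:small}

Substitute $u=\la^{1/(2-q)}v$ in \eqref{eq} for $\la>0$. By (A3) the resulting nonlinearity extends continuously to $\la=0$, where the problem reads
\begin{equation}\label{sub}
-\De v=c(x)[v]^{q-1},\qquad v\in X .
\end{equation}
If $\ov\Om$ is diffeomorphic to a ball, the disc theorem \cite[Chapter~8]{Hi} provides a diffeomorphism $\Xi:\ov\Om\to\ov{B_1}$ that is an isometry near $x_0=\Xi^{-1}(0)$. In this case we set $r=|\Xi|$ and $d=N-1$. Otherwise we take a diffeomorphism $\Xi:\ov\Om\to\ov{B_2}\setminus B_1$ and set $r=|\Xi|-1$ and $d=0$; conditions at $x_0$ are then to be ignored. Let $c_0\in\cP$ be smooth and constant near $x_0$. Such weights are dense. Let $0<\eta<\min c_0$.

{\it Step 1: A solution with $j$ nodal spheres.}\; Consider
\[
U''+\frac drU'+[U]^{q-1}=0,\qquad e=\frac12U'^2+\frac1q|U|^q,\qquad e'=-\frac drU'^2 .
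\]
For $d=0$ the solution with $U(0)=0$, $U'(0)=1$ is periodic. For $d>0$ take a solution with $U(0)=1$, $U'(0)=0$. Since $-2de/r\le e'\le0$, it is global, its zeros are simple, and $|U|\le1$. Thus $|U|^{q-2}\ge1$, and Sturm comparison with Bessel's equation shows that it has infinitely many zeros. In both cases we replace $U$ by $k^{-2/(2-q)}U(k\,\cdot)$, where $k$ is the $(j+1)$st positive zero. Then $U$ has exactly $j$ zeros in $(0,1)$, $U(1)=0$, and $\omega:=\max_{[0,1]}e^{1/q-1/2}\to0$ as $j\to\infty$. With constants independent of $j$,
\begin{equation}\label{U bounds}
|U'|\le Ce^{1/2},\qquad|U|\le C\omega e^{1/2},\qquad|U|\le C\omega^2|U|^{q-1}.
\end{equation}
Define
\[
A_0=\Big(\frac{c_0}{|\nabla r|^2}\Big)^{\frac1{2-q}},\qquad
A_1=\frac{A_0\De r+2\nabla A_0\cdot\nabla r}{|\nabla r|^2}-\frac{dA_0}r .
\]
These functions are smooth on $\ov\Om$, and $A_1$ and $\De A_0$ vanish near $x_0$. Writing $U=U(r(x))$, we have
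\[
\De(A_0U)=-c_0[A_0U]^{q-1}+A_1|\nabla r|^2U'+U\De A_0 .
\]
The term containing $U'$ does not vanish on the nodal set and has to be removed. Set $H=U^2U'/(4e)$ and $\nu=|U|^q/e\in[0,q]$. The differential equation gives
\[
H'=U-\frac{q+4}{4q}\,\nu U+\frac dr\Big(1-\frac{2\nu}q\Big)H .
\]
On the support of $A_1$ the function $d/r$ and its derivative are bounded, and $|\nu'|\le C|U|^{q-1}e^{-1/2}+C$. There \eqref{U bounds} yields $|H|\le C\omega|U|$, $|H'|\le C|U|$ and
\[
|H''-U'|\le C\big(|U|^qe^{-1/2}+|U|\big)\le C\omega|U|^{q-1}.
\]
Hence $v_1=A_0U-A_1H$ satisfies
\[
v_1=A_0U\,(1+O(\omega)),\qquad-\De v_1=c_0[A_0U]^{q-1}(1+O(\omega)).
\]
For fixed $j$ we have $H=O(U^2)$ and $H''-U'=O(|U|)$, so both relative errors tend to $0$ at the zeros of $U$. Thus $c_1=-\De v_1/[v_1]^{q-1}$ extends continuously to $\ov\Om$, and $\|c_1-c_0\|_\infty<\eta$ for all large $j$. Fix such a $j$. The function $v_1$ solves \eqref{sub} with $c=c_1$. It vanishes exactly on $\pa\Om$ and on $j$ level sets of $r$, and $\nabla v_1\ne0$ there.

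{\it Step 2: Nondegeneracy.}\; Consider all pairs $(c,v)$ solving \eqref{sub} such that $c\in\cP$, $\|c-c_0\|_\infty<\eta$, $v-v_1\in C_c^\infty(\{v_1\ne0\})$ and $v$ has the same sign as $v_1$. Since $q-2>-1$, the trace inequality on hypersurfaces parallel to the nodal set gives
\[
\int_{\{|v|<t\}}|v|^{q-2}\phi^2\le Ct^{q-1}\|\nabla\phi\|_{L^2}^2\qquad\text{for }\phi\in H^1_0(\Om)\text{ and small }t>0 .
\]
So $H^1_0(\Om)$ embeds compactly into $L^2(|v|^{q-2}dx)$. With $V=(q-1)c|v|^{q-2}$, the kernel $K$ of $-\De-V$ in $H^1_0(\Om)$ is finite-dimensional. Choose a pair for which $\dim K$ is minimal. We claim that $K=\{0\}$.

Let $\psi\in C_c^\infty(\{v\ne0\})$. For small $t$ the function $v+t\psi$ belongs to an admissible pair, with potential $V_t$ and kernel $K_t$; see Lemma~\ref{Lem eikonal}. By the estimate above, $L^2$-orthonormal bases of $K_t$ are bounded in $H^1_0(\Om)$. Along a sequence $0\ne t\to0$ they converge in $L^2$ to an orthonormal system in $K$, which is a basis by minimality. So each $\phi\in K$ is a limit of functions $\phi_t\in K_t$. Testing each equation with the other solution gives $\int(V_t-V)\phi\phi_t=0$. Dividing by $t$ we get $\int\dot V\phi^2=0$. This holds for all $\psi$, so Lemma~\ref{Lem eikonal} yields
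\[
|\nabla(\phi/v)|^2=(q-2)c|v|^{q-2}(\phi/v)^2\quad\text{in }\{v\neq0\}.
\]
Since $q<2$, this forces $\phi=0$.

{\it Step 3: The degree.}\; For $0\le t\le\frac12$ consider the equation
\begin{equation}\label{homotopy}
-\De\phi=(1-t)c\big([v+\phi]^{q-1}-[v]^{q-1}\big)+tc\big([v]^{q-1}-[v-\phi]^{q-1}\big)
\end{equation}
in $X$. For $t=0$ it says that $v+\phi$ solves \eqref{sub}, and for $t=\frac12$ it is odd in $\phi$. Suppose that it has solutions $(t_k,\phi_k)$ with $0\ne\phi_k\to0$ in $X$. The elementary inequality
\[
0\le\frac{[z+w]^{q-1}-[z]^{q-1}}w\le2|z|^{q-2}\qquad(z,w\ne0)
\]
shows that $-\De\phi_k=V_k\phi_k$ with $0\le V_k\le2c|v|^{q-2}$ and $V_k\to V$ almost everywhere. By the compact embedding from Step~2, a subsequence of $\phi_k/\|\nabla\phi_k\|_{L^2}$ converges weakly to some $\phi\in K$ with $\int V\phi^2=1$. This is impossible.

By homotopy invariance and Borsuk's theorem, the map $w\mapsto w-(-\De)^{-1}(c[w]^{q-1})$ has odd degree on every sufficiently small ball $\cO\subset X$ around $v$, and likewise on $-\cO$. Since $\nabla v\ne0$ on $\{v=0\}$, we can take $\cO$ so small that all elements of $\pm\cO$ have the nodal structure described in (ii).

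{\it Step 4: Conclusion.}\; Call $j$ admissible for $c\in\cP$ if there is a ball $\cO$ with this nodal structure on which the degree is defined and odd. For fixed $j$ this is an open condition on $c$. By Steps~1--3, for each $n$ the weights that have an admissible $j\ge n$ are dense. Hence for $c$ in a residual set, the set $J$ of admissible $j$ is infinite.

Let $j\in J$. By compactness there is $\La_j>0$ such that the problem for $v=\la^{-1/(2-q)}u$ has no solution on $\pa(\pm\cO)$ for $0\le\la\le\La_j$. The continuation principle gives compact connected sets of solutions in $[0,\La_j]\times(\pm\cO)$ which project onto $[0,\La_j]$. Their images under $(\la,v)\mapsto(\la,\la^{1/(2-q)}v)$ are the sets $\cD_j^\pm$. \qed

\section{Appendix A - The entire solution}

Here we prove Proposition~\ref{Prop A}. We start from a positive solution $U\in H^1_0(S)$ of $-\De U=U^{p-1}$ in the planar strip $S=\{(s,t):0<s<\pi\}$. Such a solution exists for every $p>2$; see \cite{AT,Es}. It tends to $0$ as $|t|\to\infty$. Comparison with $\cos(\frac s2-\frac\pi4)e^{-|t|/4}$ and gradient estimates give
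\begin{equation}\label{U decay}
U(s,t)\le Ce^{-|t|/4}\sin s .
\end{equation}
We extend $U$ to an odd $2\pi$-periodic function of $s$. By Hopf's lemma, $\pa_sU\ne0$ for $s\in\pi\Z$. The plan is to bend the line $t=0$ into a large closed hypersurface of $\R^N$. No nondegeneracy of $U$ is needed.

For a large integer $n$ we write $x_1+ix_2=\varrho e^{i\vartheta}$ and set
\[
y=(\varrho-n,x_3,\dots,x_N),\qquad s=n\vartheta,\qquad t=\jb y-\sqrt n .
\]
Let $\Si_n$ be the wedge $\{\varrho>0,\ 0<s<\pi\}$. We also admit $n=\infty$; then $\Si_\infty=S\times\R^{N-2}$, and $s,t$ are the first two Cartesian coordinates. Functions of $(s,t)$ are regarded as functions of $x$. Let $\cG_n$ be the Green operator of $-\De$ in $\Si_n$.

{\it Step 1: A barrier.}\; Let $h(t)=(\mu^2+t^2)^{-m/2}$ with $\mu\ge1$, and let $\Theta=h(t)\sin s$. For finite $n$ we have $\nabla s\perp\nabla t$, $\De s=0$, $|\nabla s|=n/\varrho$, $|\nabla t|\le1$ and $|\De t|\le(N-1)\jb y^{-1}+\varrho^{-1}$. Hence, with $C=C(N,m)$,
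\[
\frac{|\De(h(t))|}{h(t)}\le\frac C{\mu^2+t^2}+\frac C{(\mu^2+t^2)^{1/2}}\Big(\frac1{\jb y}+\frac1\varrho\Big).
\]
If $\varrho\le2n$, the right hand side is at most $C\mu^{-1}n^2\varrho^{-2}$. If $\varrho\ge2n$ and $n\ge4$, then $\jb y\ge t\ge\varrho/4$, and it is at most $C\varrho^{-2}$. We fix $\mu$ large. For all large $n$ we then obtain
\[
-\De\Theta\ge\frac{n^2}{2\varrho^2}\,\Theta\ge\frac18\jb t^{-2}\Theta\quad\text{in }\Si_n .
\]
The inequality between the outer terms also holds for $n=\infty$. A positive superharmonic function dominates the Green potential of its Riesz measure, so
\begin{equation}\label{Green}
\cG_n(\jb t^{-2}\Theta)\le8\Theta .
\end{equation}

{\it Step 2: An equation with prescribed core.}\; By \eqref{U decay} there is $K>0$ with $U\le K\Theta$ and $U^{p-1}\le\frac K{16}\jb t^{-2}\Theta$ for $0<s<\pi$. Since $m(p-2)>2$, there is $t_0$ with
\[
(p-1)(Kh(t))^{p-2}\le\tfrac1{16}\jb t^{-2}\quad\text{for }|t|\ge t_0 .
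\]
Let $\chi=\chi(t)\in[0,1]$ be continuous, equal to $1$ for $|t|\le t_0$ and to $0$ for $|t|\ge t_0+1$. By \eqref{Green} the map
\[
\cT_n(W)=\cG_n\big(\chi U^{p-1}+(1-\chi)W^{p-1}\big)
\]
sends the set of measurable functions with $0\le W\le K\Theta$ into itself, and it has Lipschitz constant $\frac12$ for the norm $\|W/\Theta\|_\infty$. Let $W_n>0$ be its unique fixed point.

For finite $n$ we extend $W_n$ by odd reflections in the faces of the wedge. The extension satisfies
\begin{equation}\label{Wn}
-\De W_n=\chi[U]^{p-1}+(1-\chi)[W_n]^{p-1},\qquad|W_n|\le Kh(t),
\end{equation}
for $\varrho>0$. The axis $\varrho=0$ has capacity zero, so the equation holds in $\R^N$. By elliptic estimates $W_n\in C^1(\R^N)$ and $|W_n|+|\nabla W_n|\le C_n\jb x^{-m}$. Property (B3) holds by construction.

{\it Step 3: The weight.}\; Let $M_n=\{|t|\le t_0+1\}$, a compact set which for large $n$ does not meet the axis. On bounded ranges of $t$ we have $|y|=\sqrt n+O(1)$ and $\varrho/n\to1$. Thus $|\nabla s|,|\nabla t|\to1$ there, and the second derivatives of $s$ and $t$ tend to $0$.

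Let $x_n\in M_n\cap\ov{\Si_n}$. After applying isometries of $\R^N$ and passing to a subsequence, the points $x_n$ converge, $(s,t)$ converges in $C^2_{loc}$ to the first two Cartesian coordinates, and by \eqref{Wn} $W_n$ converges in $C^1_{loc}$ to some $W_*$. In $\Si_\infty$ we have $0\le W_*\le K\Theta$. The function $W_*-\cT_\infty(W_*)$ is bounded and harmonic in this slab and vanishes on its boundary, so it is zero. For the same reason $U=\cT_\infty(U)$. Uniqueness of the fixed point gives $W_*=U$.

It follows that $W_n-U$ and $\pa_s(W_n-U)$ tend to $0$ uniformly on $M_n$. Both $W_n$ and $U$ vanish for $s\in\pi\Z$, where $\pa_sU\ne0$. So $W_n/U$ extends continuously to $M_n$ and tends to $1$ uniformly there. By \eqref{Wn} we have $-\De W_n=b[W_n]^{p-1}$ with
\[
b=\chi\,(U/W_n)^{p-1}+1-\chi .
\]
For large $n$ the pair $(b,W_n)$ satisfies (B1)--(B3). \qed

\section{Appendix B - Proof of Proposition \ref{Prop B}}

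The following computation is used with $r=p$ here and with $r=q$ in Section~\ref{sec:small}.

\begin{lem}\label{Lem eikonal}
Let $r>1$, let $b$ be continuous on an open set $\Si$, and let $W\in C^1(\Si)$ be a solution of $-\De W=b[W]^{r-1}$ without zeros. Set $V^0=b|W|^{r-2}$. For $\psi\in C_c^\infty(\Si)$ and small $t$ define the continuous functions
\[
W_t=W+t\psi,\qquad b_t=\frac{b[W]^{r-1}-t\De\psi}{[W_t]^{r-1}},\qquad V_t=(r-1)b_t|W_t|^{r-2},
\]
so that $-\De W_t=b_t[W_t]^{r-1}$, and let $\dot V=\pa_tV_t|_{t=0}$. If $-\De\phi=(r-1)V^0\phi$ in $\Si$ and $\int\dot V\phi^2=0$ for all $\psi$, then $z=\phi/W$ satisfies
\[
|\nabla z|^2=(r-2)V^0z^2\quad\text{in }\Si .
\]
\end{lem}

\begin{proof}
From $V_t=(r-1)(V^0W-t\De\psi)/(W+t\psi)$ we get
\[
\dot V=-(r-1)\frac{\De\psi+V^0\psi}W .
\]
So the hypothesis means that $(\De+V^0)(Wz^2)=0$. Since $(\De+V^0)W=0$, this reads $\operatorname{div}(W^2\nabla z^2)=0$. In the same way the equation for $\phi$ reads $\operatorname{div}(W^2\nabla z)=-(r-2)V^0W^2z$. The functions $W$ and $z$ lie in $W^{2,s}_{loc}$ for all $s<\infty$, and hence
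\[
0=\tfrac12\operatorname{div}(W^2\nabla z^2)=W^2\big(|\nabla z|^2-(r-2)V^0z^2\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop B}]
Let $(b,W)$ satisfy (B1)--(B3), and let $\phi$ be a bounded solution of $-\De\phi=V\phi$. Put $Q(\phi)=\int V\phi$. By \eqref{V decay}, $\Ga*(V\phi)-Q(\phi)\Ga\to0$ at infinity, at a rate depending only on $C_V$ and $\|\phi\|_\infty$. By Liouville's theorem,
\begin{equation}\label{LS}
\phi=\phi(\infty)+\Ga*(V\phi)
\end{equation}
with a constant $\phi(\infty)$. If $N=2$, boundedness forces $Q(\phi)=0$. So in all dimensions $\phi\to\phi(\infty)$ at infinity at a uniform rate. Let $K^0$ be the space of bounded solutions with $\phi(\infty)=0$, and $K^1$ the space of those with $Q(\phi)=0$. Then (B4) is equivalent to $K^0=K^1=\{0\}$.

Elliptic estimates and the uniform behaviour at infinity give the following compactness property. Suppose that $V_k\to V$ uniformly with a common bound \eqref{V decay}, and that $\phi_k$ are uniformly bounded solutions for $V_k$. Then a subsequence converges uniformly on $\R^N$ to a solution for $V$, and $\phi_k(\infty)$ and $\int V_k\phi_k$ pass to the limit. In particular $K^0$ and $K^1$ are finite-dimensional. By Proposition~\ref{Prop A} we may choose a pair satisfying (B1)--(B3) for which $\dim K^0+\dim K^1$ is minimal.

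Let $\Si$ be one of the open wedges which form $\{W\ne0\}$, and let $\psi\in C_c^\infty(\Si)$. For small $t$ the pair $(b_t,W_t)$ from Lemma~\ref{Lem eikonal}, unchanged outside $\Si$, again satisfies (B1)--(B3). Let $K_t^0,K_t^1$ be its spaces, and choose bases that are orthonormal in $L^2(\jb x^{-N-1}dx)$. These stay bounded in $L^\infty$ as $t\to0$. Otherwise the compactness property would produce a function with maximum norm $1$ and weighted $L^2$-norm $0$. Along a sequence $0\ne t\to0$ the bases therefore converge uniformly to orthonormal systems in $K^0$ and $K^1$. By minimality both systems are bases.

Hence each $\phi\in K^i$, $i\in\{0,1\}$, is a uniform limit of functions $\phi_t\in K^i_t$. From \eqref{LS} and the symmetry of $\Ga$ we get
\[
\int(V_t-V)\phi\phi_t=\phi(\infty)\int V_t\phi_t-\phi_t(\infty)\int V\phi=0 .
\]
Dividing by $t$ gives $\int\dot V\phi^2=0$. As $\psi$ was arbitrary, Lemma~\ref{Lem eikonal} and \eqref{V decay} show that $z=\phi/W$ satisfies
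\[
|\nabla z|\le C\jb x^{-2}|z|\quad\text{in }\Si .
\]
The wedge $\Si$ is convex, and the integrals of $\jb x^{-2}$ over line segments are uniformly bounded. By Gronwall's inequality, either $z\equiv0$ in $\Si$, or $z$ is bounded and has no zero in $\Si$. In the second case $\phi$ vanishes on $\pa\Si$, and Green's formula together with the decay of $W$ and $\nabla W$ gives
\[
0=\int_\Si(\phi\De W-W\De\phi)=(p-2)\int_\Si b|W|^pz\ne0 .
\]
This contradiction shows that $\phi=0$ in every wedge. Thus $K^0=K^1=\{0\}$.
\end{proof}

\begin{thebibliography}{DMPP11}

\bibitem[ABC94]{ABC} A.~Ambrosetti, H.~Brezis, G.~Cerami, \emph{Combined effects of concave and convex nonlinearities in some elliptic problems}, J. Funct. Anal. 122 (1994), 519--543.

\bibitem[AT83]{AT} C.~J. Amick, J.~F. Toland, \emph{Nonlinear elliptic eigenvalue problems on an infinite strip -- global theory of bifurcation and asymptotic bifurcation}, Math. Ann. 262 (1983), 313--342.

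\bibitem[Bah81]{Ba} A.~Bahri, \emph{Topological results on a certain class of functionals and application}, J. Funct. Anal. 41 (1981), 397--427.

\bibitem[BB81]{BB} A.~Bahri, H.~Berestycki, \emph{A perturbation method in critical point theory and applications}, Trans. Amer. Math. Soc. 267 (1981), 1--32.

\bibitem[BL88]{BL} A.~Bahri, P.-L. Lions, \emph{Morse index of some min-max critical points. I. Application to multiplicity results}, Comm. Pure Appl. Math. 41 (1988), 1027--1037.

\bibitem[BM15]{BM} T.~Bartsch, R.~Mandel, \emph{Infinitely many global continua bifurcating from a single solution of an elliptic problem with concave-convex nonlinearity}, arXiv preprint, 2015.

\bibitem[BW95]{BW} T.~Bartsch, M.~Willem, \emph{On an elliptic equation with concave and convex nonlinearities}, Proc. Amer. Math. Soc. 123 (1995), 3555--3561.

\bibitem[CM97]{CM} D.~Cioranescu, F.~Murat, \emph{A strange term coming from nowhere}, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, Boston, 1997, 45--93.

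\bibitem[DMPP11]{DMPP} M.~del Pino, M.~Musso, F.~Pacard, A.~Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011), 2568--2597.

\bibitem[Est83]{Es} M.~J. Esteban, \emph{Nonlinear elliptic problems in strip-like domains: symmetry of positive vortex rings}, Nonlinear Anal. 7 (1983), 365--379.

\bibitem[FHT88]{FHT} R.~Figari, H.~Holden, A.~Teta, \emph{A law of large numbers and a central limit theorem for the Schr\"odinger operator with zero-range potentials}, J. Statist. Phys. 51 (1988), 205--214.

\bibitem[Hir76]{Hi} M.~W. Hirsch, \emph{Differential Topology}, Springer, New York, 1976.

\bibitem[LL26]{LL} C.~Li, S.~Li, \emph{A proof for the conjecture on superlinear problems with Ambrosetti-Rabinowitz condition}, arXiv:2601.14825.

\bibitem[Maw99]{Ma} J.~Mawhin, \emph{Leray--Schauder degree: a half century of extensions and applications}, Topol. Methods Nonlinear Anal. 14 (1999), 195--228.

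\bibitem[MP23]{MP} R.~Molle, D.~Passaseo, \emph{On the Bahri--Lions conjecture for elliptic equations with non-symmetric nonlinearities}, Calc. Var. Partial Differential Equations 62 (2023), Paper No.~177.

\bibitem[Poh65]{Po} S.~I. Pohozaev, \emph{Eigenfunctions of the equation $\De u+\la f(u)=0$}, Soviet Math. Dokl. 6 (1965), 1408--1411.

\bibitem[Rab82]{Ra} P.~H. Rabinowitz, \emph{Multiple critical points of perturbed symmetric functionals}, Trans. Amer. Math. Soc. 272 (1982), 753--769.

\bibitem[RT75]{RT} J.~Rauch, M.~Taylor, \emph{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. 18 (1975), 27--59.

\bibitem[ST79]{ST} J.-C. Saut, R.~Temam, \emph{Generic properties of nonlinear boundary value problems}, Comm. Partial Differential Equations 4 (1979), 293--319.

\bibitem[Str80]{St} M.~Struwe, \emph{Infinitely many critical points for functionals which are not even and applications to superlinear boundary value problems}, Manuscripta Math. 32 (1980), 335--364.

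\bibitem[Tan89]{Ta} K.~Tanaka, \emph{Morse indices at critical points related to the symmetric mountain pass theorem and applications}, Comm. Partial Differential Equations 14 (1989), 99--128.

\bibitem[Wan01]{Wa} Z.-Q. Wang, \emph{Nonlinear boundary value problems with concave nonlinearities near the origin}, NoDEA Nonlinear Differential Equations Appl. 8 (2001), 15--33.

\end{thebibliography}

\end{document}
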